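\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cmax}{\overline{c}}
\newcommand{\cmin}{\underline{c}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vn}[1]{\left\|#1\right\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
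\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}

\begin{document}

\title{Large deviations of the trajectory of empirical measures and of the stationary states of non-reversible spin-flip systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider translation invariant spin-flip systems on $\bZ^d$ with strictly positive rates of finite range. We prove that the trajectory of the empirical measure, formed from the translates of a single configuration, satisfies the large deviation principle with the Lagrangian rate function put forward by van Enter, Fern\'andez, den Hollander and Redig.

We then use the Lagrangian to analyse stationary measures, assuming neither reversibility nor the Gibbs property. If the system is uniformly ergodic, at however slow a rate, its stationary measure satisfies the process level large deviation principle. The relative entropy density exists, equals the quasi-potential, and vanishes only at the stationary measure. This covers every ergodic attractive system.

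In the non-ergodic case, we show that a phase that erodes islands in linear time has zero relative entropy density with respect to every stationary measure. In particular, the two phases of Toom's model with small two-sided noise have zero relative entropy density with respect to each other. All stationary measures of the continuous time model have the same rate function for the density, and it vanishes exactly on the coexistence interval.
\end{abstract}

\section{Introduction}

Kraaij \cite{Kr18}, building on the work of Dawson and G\"artner \cite{DG87} on diffusions, showed that for independent copies of a Feller process with a suitable core, the cost of a trajectory of empirical distributions is the time integral of a Lagrangian. Interacting particle systems are among his examples, but the average is then taken over independent copies of the entire lattice. In statistical mechanics one observes a single system and averages over translations. This leads to the empirical measure
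\begin{equation} \label{eqn:empirical}
L_n(\sigma) := n^{-d} \sum_{x \in \Lambda_n} \delta_{\tau_x \sigma}, \qquad \Lambda_n := \{0,\dots,n-1\}^d,
\end{equation}
whose terms are dependent. For spin-flip dynamics, van Enter, Fern\'andez, den Hollander and Redig \cite{EFHR10} computed the limiting Hamiltonian of $t \mapsto L_n(\sigma_t)$, see also \cite{RW13}. They based their account of dynamical Gibbs-non-Gibbs transitions on the resulting rate function
\begin{equation} \label{eqn:intro_rate}
I(\gamma) = I_0(\gamma(0)) + \int_0^T \cL(\gamma(t),\dot\gamma(t)) \, \dd t .
\end{equation}
Their derivation follows the scheme of Feng and Kurtz \cite{FK06}. That scheme requires a comparison principle which, to our knowledge, has not been verified in this setting. In \cite{Kr16}, a large deviation principle is obtained for nearest-neighbour systems and the form \eqref{eqn:intro_rate} is conjectured.

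A Lagrangian also gives access to an older question: how much of equilibrium thermodynamics survives for stationary states without detailed balance? Under a Gibbs measure, $L_n$ satisfies the large deviation principle, the relative entropy density exists and is the rate function, and it vanishes between coexisting phases \cite{Ge11}. For non-reversible dynamics such statements are available at high noise, where the stationary measure is Gibbs \cite{LMS90}, or under a decoupling hypothesis on the measure \cite{Pf02}. Lebowitz and Schonmann \cite{LS88} obtained large deviations for the density under positively correlated invariant measures of attractive systems. They argued that non-reversible stationary measures should in general not be Gibbs, see also \cite[Section 4.5.4]{EFS93}. Averages over both space and time were treated by Dai Pra \cite{DP93}.

\smallskip

For systems with strictly positive rates of finite range, in any dimension, we prove the following.
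\begin{enumerate}[(a)]
\item The large deviation principle holds with rate function \eqref{eqn:intro_rate}.
\item The stationary measure of a uniformly ergodic system satisfies the process level large deviation principle. The rate function is both the relative entropy density and the quasi-potential of $\cL$, and it has a single zero. For attractive systems this applies throughout the uniqueness regime.
\item A stationary phase that erodes islands in linear time has zero relative entropy density with respect to all stationary measures. This applies to the phases of Toom's model \cite{To80} at low noise, in continuous and in discrete time.
\end{enumerate}

Result (c) should be set against earlier work on Toom's model. A positive relative entropy density between two stationary phases would show that they are not Gibbs \cite{Ku84,EFS93}. The quantity has been studied numerically for this reason, and a positive value was reported near the critical point \cite{Ma98}. For one-sided noise, Fern\'andez and Toom \cite{FT03} proved that a large aligned droplet has a cost of at most surface order, and Ponselet \cite{Po13} gave the matching bound in two dimensions. The construction in \cite{FT03} relies on the droplet not being disturbed by the noise, and does not cover two-sided noise.

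\smallskip

The basic step in our proofs is a convexity inequality. It bounds the Lagrangian of \cite{Kr18} for a finite block by the volume of the block times $\cL$, up to a boundary term. Trajectories of finite cost can therefore be realised by independent blocks, and no comparison principle is needed. For (b) we follow the quasi-potential strategy of Freidlin and Wentzell \cite{FW98}, used for lattice gases in \cite{BG04}. Weak closeness of two measures is not enough to pass cheaply from one to the other, so we work with Ornstein's $\bar d$-distance and Marton's transport inequality \cite{Mar96}. For (c), note that a phase that erodes islands can be created with a fixed fraction of space left out, because the dynamics fills the holes free of charge. Its cost $V$ thus satisfies $V \leq \lambda V$ for some $\lambda < 1$.

\smallskip

Section \ref{sect:results} contains the definitions and the main theorems. Section \ref{sect:blocks} develops the estimates for the action and for the dynamics in finite blocks. They are used for trajectories in Section \ref{sect:path} and for stationary measures in Section \ref{sect:stationary}. In Section \ref{sect:examples} we verify our conditions for attractive systems and for Toom's model. The latter needs a renormalisation lemma, which is proved in the appendix.

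\section{Preliminaries and main results} \label{sect:results}

Let $\Omega = \{0,1\}^{\bZ^d}$. Distances on lattices are taken in the maximum norm $|\cdot|$. We write $(\tau_x\sigma)(y) = \sigma(x+y)$, $\sigma^x$ for $\sigma$ with the spin at $x$ flipped, and $\nabla_x f(\sigma) = f(\sigma^x) - f(\sigma)$. The space of local functions is denoted by $D$, and $\tn{f} := \sum_x \vn{\nabla_x f}$, where $\vn{\cdot}$ is the supremum norm. The set $\cP(\Omega)$ of probability measures carries the weak topology, $\cP_\tau(\Omega)$ is the subset of translation invariant measures, and $\ip{f}{\mu} = \int f \, \dd\mu$.

Relative entropy is denoted by $H(\cdot \,|\, \cdot)$, and $\nu_G$ is the marginal of $\nu$ on $G \subseteq \bZ^d$. We write $\underline{h}(\nu\,|\,\mu)$ and $\overline{h}(\nu\,|\,\mu)$ for the lower and upper limits of
\begin{equation*}
n^{-d} H(\nu_{\Lambda_n} \,|\, \mu_{\Lambda_n}).
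\end{equation*}
If they agree, their value $h(\nu\,|\,\mu)$ is the relative entropy density. All large deviation principles (LDPs) below have speed $n^d$.

\smallskip

Throughout, $c \in D$ is a function that depends on the spins within distance $r \geq 1$ of the origin and satisfies $\cmin \leq c \leq \cmax$, where $0 < \cmin \leq 1 \leq \cmax$. We put $c_x = c \circ \tau_x$ and consider the Feller process $\{\sigma_t\}_{t \geq 0}$ with generator $Af = \sum_x c_x \nabla_x f$, see \cite{Li85}. Its semigroup is $S(t)$, and $\PR_\sigma$ is its law when started from $\sigma$.

We use the following graphical construction. For each $x \in \bZ^d$ and $w \in \{0,1\}$ there is an independent Poisson clock $(x,w)$ of rate $\cmax$, and each ring carries an independent mark, uniform on $[0,\cmax]$. When $(x,w)$ rings, the spin at $x$ flips if it differs from $w$ and the mark is at most $c_x(\sigma)$.

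Following \cite{EFHR10}, define for $f \in D$, $\mu \in \cP(\Omega)$ and linear functionals $u$ on $D$
\begin{gather*}
\cD f := \sum_x \nabla_0 (f \circ \tau_x), \qquad \cH(\mu,f) := \ip{c\,(e^{\cD f} - 1)}{\mu}, \\
\cL(\mu,u) := \sup_{f \in D} \left\{ \ip{f}{u} - \cH(\mu,f) \right\}.
\end{gather*}

\begin{definition}
A path $\gamma$ belongs to $\cA\cC$ if it takes values in $\cP_\tau(\Omega)$ and $t \mapsto \ip{f}{\gamma(t)}$ is locally absolutely continuous for every $f \in D$. Since $D$ has countable dimension, $\dot\gamma(t)$ then exists as a linear functional on $D$ for almost every $t$. The action on a time interval $[s,t]$ is
\begin{equation*}
\cA_{[s,t]}(\gamma) := \begin{cases} \int_s^t \cL(\gamma(v),\dot\gamma(v)) \, \dd v & \text{if } \gamma \in \cA\cC, \\ \infty & \text{otherwise}. \end{cases}
\end{equation*}
\end{definition}

\begin{theorem} \label{The:path}
Take a sequence of initial laws under which $L_n(\sigma_0)$ satisfies the LDP on $\cP(\Omega)$ with rate function $I_0$. Then $\{L_n(\sigma_t)\}_{t \in [0,T]}$ satisfies the LDP on the Skorokhod space $D_{\cP(\Omega)}([0,T])$ with good rate function $I_0(\gamma(0)) + \cA_{[0,T]}(\gamma)$.
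\end{theorem}

This includes Gibbs initial laws, as well as deterministic initial configurations whose empirical measures converge. For stationary measures, the relevant object is the quasi-potential
\begin{equation} \label{eqn:quasipotential}
U(\nu) := \inf \left\{ \int_{-\infty}^0 \cL(\gamma(t),\dot\gamma(t)) \, \dd t \,\middle|\, \gamma \in \cA\cC, \ \gamma(0) = \nu \right\}, \qquad \nu \in \cP(\Omega).
\end{equation}

\begin{condition}[Uniform ergodicity] \label{cond:ergodic}
There is a function $\phi$ with $\phi(t) \to 0$ as $t \to \infty$ such that $|S(t)f(\sigma) - S(t)f(\eta)| \leq \phi(t)\tn{f}$ for all $f \in D$ and $\sigma,\eta \in \Omega$.
\end{condition}

The condition implies that the stationary measure is unique, and hence translation invariant. No rate of decay is required. For attractive systems the condition is equivalent to uniqueness of the stationary measure, see Proposition \ref{prop:attractive}.

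\begin{theorem} \label{The:ergodic}
Let Condition \ref{cond:ergodic} hold and let $\mu$ be the stationary measure.
\begin{enumerate}[(a)]
\item Under $\mu$, $L_n$ satisfies the LDP on $\cP(\Omega)$ with the convex rate function $U$.
\item For every $\nu \in \cP_\tau(\Omega)$, $h(\nu\,|\,\mu)$ exists, is finite, and equals $U(\nu)$.
\item For $\nu \in \cP_\tau(\Omega)$, $h(\nu\,|\,\mu) = 0$ if and only if $\nu = \mu$.
\end{enumerate}
\end{theorem}

We turn to systems that may have several stationary measures.

\begin{definition} \label{def:erosion}
Let $\nu \in \cP_\tau(\Omega)$ be stationary and let $\sigma_0$ have law $\nu$. Consider the event that every initial configuration that agrees with $\sigma_0$ outside $\Lambda_\ell$, run with the same clocks, is in state $\sigma_{K\ell}$ at time $K\ell$. We say that $\nu$ \emph{erodes linearly} if, for some $K < \infty$, the probability of this event tends to $1$ along a sequence $\ell \to \infty$.
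\end{definition}

Recall that the system is attractive if $c$ is increasing on $\{\sigma(0) = 0\}$ and decreasing on $\{\sigma(0) = 1\}$. The graphical construction then preserves the order, and $\delta_{\mathbf{0}}S(t)$ and $\delta_{\one}S(t)$ converge to the smallest and the largest stationary measure, $\mu^0$ and $\mu^1$.

\begin{theorem} \label{The:erosion}
\begin{enumerate}[(a)]
\item Suppose that $\nu$ erodes linearly. Then for every stationary measure $\mu$ we have $h(\nu\,|\,\mu) = 0$, and $n^{-d}\log\mu[L_n \in O] \to 0$ for every neighbourhood $O$ of $\nu$.
\item Suppose that the system is attractive and that $\mu^0$ and $\mu^1$ erode linearly. Let $f \in D$ be increasing. Under every stationary measure, $\ip{f}{L_n}$ satisfies the LDP with the same convex rate function
\begin{equation*}
u_f(y) := \inf\{U(\nu) \mid \ip{f}{\nu} = y\},
\end{equation*}
and $u_f(y) = 0$ if and only if $\ip{f}{\mu^0} \leq y \leq \ip{f}{\mu^1}$.
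\end{enumerate}
\end{theorem}

Toom's north-east-centre model in continuous time is the attractive system on $\bZ^2$ with
\begin{equation} \label{eqn:Toom}
c(\sigma) = 1_{\{\sigma(e_1) = \sigma(e_2) \neq \sigma(0)\}} + \theta_1 (1 - \sigma(0)) + \theta_0\,\sigma(0).
\end{equation}

\begin{theorem} \label{The:Toom}
There is $\theta^* > 0$ such that for $0 < \theta_0,\theta_1 \leq \theta^*$ the phases $\mu^0$ and $\mu^1$ of \eqref{eqn:Toom} are distinct and erode linearly. Hence both parts of Theorem \ref{The:erosion} apply, and
\begin{equation*}
h(\mu^0 \,|\, \mu^1) = h(\mu^1 \,|\, \mu^0) = 0.
\end{equation*}
\end{theorem}

That the phases are distinct is Toom's stability theorem \cite{To80,BG91,Gr99}. Proposition \ref{prop:eroder} gives linear erosion for a class of systems that need not be attractive, and Proposition \ref{prop:PCA} treats Toom's original automaton.

\begin{remark}
For Toom's model we do not obtain the full process level LDP, but only the two-sided bounds of Proposition \ref{prop:bounds}, which hold for all systems considered here. Our results do not decide whether the stationary measures are Gibbs.
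\end{remark}

\section{A study of the action and of the dynamics in finite blocks} \label{sect:blocks}

\subsection{The action and the quasi-potential}

Let $\mathbf{f}$ consist of times $0 = t_0 < \dots < t_k = T$ and functions $f_1,\dots,f_k \in D$. For a c\`adl\`ag path $\gamma$ in $\cP(\Omega)$, put
\begin{equation*}
J_{\mathbf{f}}(\gamma) := \sum_{i=1}^k \left( \ip{f_i}{\gamma(t_i) - \gamma(t_{i-1})} - \int_{t_{i-1}}^{t_i} \cH(\gamma(t),f_i) \, \dd t \right).
\end{equation*}
This functional is affine, and continuous for uniform convergence.

\begin{lemma} \label{lemma:action}
For continuous $\gamma : [0,T] \to \cP_\tau(\Omega)$ we have $\cA_{[0,T]}(\gamma) = \sup_{\mathbf{f}} J_{\mathbf{f}}(\gamma)$. The action is convex and has compact level sets in $C_{\cP(\Omega)}([0,T])$.
\end{lemma}

\begin{proof}
Let $M$ be the supremum. Take $f \in D$, $\lambda > 0$ and disjoint intervals $(s_i,t_i)$. Using $\pm\lambda f$ on these intervals and $0$ elsewhere gives
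\begin{equation} \label{eqn:equicontinuity}
\lambda \sum_i |\ip{f}{\gamma(t_i) - \gamma(s_i)}| \leq M + \cmax \, e^{\lambda\vn{\cD f}} \sum_i (t_i - s_i).
\end{equation}
So $M < \infty$ implies $\gamma \in \cA\cC$. For $\gamma \in \cA\cC$ the definition of $\cL$ gives $M \leq \cA_{[0,T]}(\gamma)$.

For the converse, enumerate the rational valued local functions as $g_1 = 0, g_2, \dots$ and put $\psi_j(t) = \ip{g_j}{\dot\gamma(t)} - \cH(\gamma(t),g_j)$. By monotone convergence, the action is the limit of $\int_0^T \max_{j \leq k}\psi_j \, \dd t$. Each of these integrals is at most $M$, because the $\psi_j$ are integrable and the maximising index can be approximated in measure by step functions.

Convexity and lower semi-continuity follow. Level sets are equicontinuous by \eqref{eqn:equicontinuity}, and hence compact.
\end{proof}

Put $U_T(\nu) := \inf\{\cA_{[0,T]}(\gamma) \mid \gamma(T) = \nu\}$.

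\begin{lemma} \label{lemma:U}
The functions $U_T$ and $U$ are convex and lower semi-continuous, and $U_T \uparrow U$ as $T \to \infty$. If $U(\nu) < \infty$, the infimum in \eqref{eqn:quasipotential} is attained.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:action}, $U_T$ is convex and lower semi-continuous, and its infimum is attained when finite. Clearly $U_T$ increases with $T$ and $U_T \leq U$. If $\sup_T U_T(\nu) < \infty$, shift the minimisers to $[-T,0]$ and extract a locally uniform limit by a diagonal argument. Its action on $(-\infty,0]$ is at most $\sup_T U_T(\nu)$.
\end{proof}

\subsection{Block chains and the speed of propagation}

For a cube $B \subseteq \bZ^d$, let $\partial B$ be the set of sites of $B$ within distance $r$ of its complement. The \emph{block chain} on $B$ is the Markov chain on $\{0,1\}^B$ in which $x$ flips at rate $c^B_x$, where $c_x^B = \cmax$ for $x \in \partial B$ and $c_x^B = c_x$ otherwise. It is built from the same clocks as the infinite system, and this construction preserves the order if the system is attractive. Its transition kernel is $p^B_t$. We replace the superscript $\Lambda_n$ by $n$, and measures on $\Omega$ are tacitly restricted to the block in question.

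The cost of moving from $\alpha$ to $\beta$ in time $t$ is
\begin{equation} \label{eqn:It}
I^B_t(\beta\,|\,\alpha) := \min_\pi H(\pi \,|\, \alpha \otimes p_t^B) = \sup_{g} \left\{ \ip{g}{\beta} - \ip{\log p^B_t e^g}{\alpha} \right\},
\end{equation}
where $\pi$ runs over the couplings of $\alpha$ and $\beta$, and $g$ over the functions on $\{0,1\}^B$. The second equality is finite dimensional convex duality. This is the conditional rate function of \cite{DG87,Kr18}. The chain rule for relative entropy gives
\begin{equation} \label{eqn:chain}
H(\beta \,|\, \alpha' p^B_t) \leq H(\alpha\,|\,\alpha') + I^B_t(\beta\,|\,\alpha).
\end{equation}

An optimal $\pi$ can be realised by changing the law $\mathbf{P}$ of the clocks in $B$. For $\alpha(\xi) > 0$, let $\mathbf{Q}_\xi$ have density $\frac{\dd\pi}{\dd(\alpha\otimes p_t^B)}(\xi,\zeta)$ with respect to $\mathbf{P}$, where $\zeta$ is the state at time $t$ of the chain started from $\xi$. With these \emph{tilted clocks}, the chain started from $\alpha$ has law $\beta$ at time $t$, and
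\begin{equation} \label{eqn:tilt}
\sum_\xi \alpha(\xi) H(\mathbf{Q}_\xi \,|\, \mathbf{P}) = I^B_t(\beta\,|\,\alpha).
\end{equation}

An \emph{influence path} is a sequence of rings at increasing times in $(0,t]$, such that consecutive rings occur at sites within distance $r$. Let $\cE_x(R,t)$ be the event that all influence paths that end at $x$ stay within distance $R - 2r$ of $x$. This event is determined by the clocks within distance $R$ of $x$. On it, the spin at $x$ at time $t$ is a function of the clocks and initial spins within distance $R$ of $x$. The function is the same for the infinite system and for every block chain whose cube contains these sites. The following bound is standard.

\begin{lemma} \label{lemma:speed}
There is $b = b(d,r,\cmax) \geq 2r$ such that $\PR[\cE_x(R,t)^c] \leq e^{-R/b}$ for all $R \geq b(t+1)$.
\end{lemma}

\begin{proof}
Put $b' = 2\cmax(2r+1)^d$ and $b = 2re^2b'$. Off $\cE_x(R,t)$ there is an influence path with $k = \lceil R/(2r) \rceil$ rings that ends at $x$. The expected number of such paths is at most $(b't)^k/k! \leq (eb't/k)^k \leq e^{-k}$.
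\end{proof}

\subsection{Four estimates}

The first estimate connects the Lagrangian with the block chains.

\begin{lemma} \label{lemma:projection}
For every $\gamma \in \cA\cC$, every cube $B$ and $s < t$,
\begin{equation*}
I^B_{t-s}(\gamma(t)\,|\,\gamma(s)) \leq |B| \, \cA_{[s,t]}(\gamma) + \cmax\,(t-s)|\partial B|.
\end{equation*}
\end{lemma}

\begin{proof}
Let $g$ depend on the spins in $B$ and put $\cH^B g = \sum_{y \in B} c^B_y(e^{\nabla_y g} - 1)$. We have $\cD g = \sum_{y \in B} (\nabla_y g)\circ\tau_{-y}$ and $c = c_y \circ \tau_{-y}$. For $\mu \in \cP_\tau(\Omega)$, convexity of the exponential and translation invariance give
\begin{equation*}
|B| \, \cH(\mu, g/|B|) \leq \sum_{y \in B} \ip{c_y(e^{\nabla_y g} - 1)}{\mu} \leq \ip{\cH^B g}{\mu} + \cmax\,|\partial B|.
\end{equation*}
Therefore $\ip{g}{u} - \ip{\cH^B g}{\mu} \leq |B|\cL(\mu,u) + \cmax\,|\partial B|$ for all $u$. The functions $g_v = \log p^B_{t-v}e^g$ satisfy $\partial_v g_v = -\cH^B g_v$, so for almost every $v \in [s,t]$
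\begin{equation*}
\frac{\dd}{\dd v}\ip{g_v}{\gamma(v)} = \ip{g_v}{\dot\gamma(v)} - \ip{\cH^B g_v}{\gamma(v)} \leq |B|\cL(\gamma(v),\dot\gamma(v)) + \cmax\,|\partial B|.
\end{equation*}
Integrate over $[s,t]$ and take the supremum over $g$ in \eqref{eqn:It}.
\end{proof}

Next, cutting the system into independent blocks has a cost of boundary order.

\begin{lemma} \label{lemma:cutting}
Let $G$ be a union of finitely many disjoint translates $B_i$ of $\Lambda_\ell$, let $\cT \subseteq [0,T]$ be finite, and fix an initial configuration. Let $P$ be the law of the spins in $G$ at the times in $\cT$, either for the infinite system or for the block chain on a cube containing $G$. Let $\tilde P$ be the corresponding law for independent block chains on the $B_i$. Then for all laws $Q$ and all $\eps > 0$,
\begin{equation*}
H(Q\,|\,P) \leq (1+\eps) H(Q\,|\,\tilde P) + C_\eps T |G|/\ell,
\end{equation*}
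where $C_\eps$ depends only on $\eps$ and the rates.
\end{lemma}

\begin{proof}
Let $\hat P$ be the path law on $[0,T]$ of the system in which the rates on $\bigcup_i \partial B_i$ are raised to $\cmax$. Its projection is $\tilde P$. By Girsanov's formula, its density with respect to the original path law is at most $e^{\lambda N}$, where $\lambda = \log(\cmax/\cmin)$ and $N$ is the number of flips in $\bigcup_i \partial B_i$. Under $\hat P$, $N$ is Poisson with mean at most $2dr\cmax\,T|G|/\ell$.

We may assume that $Q \ll \tilde P$. Let $\hat Q$ have density $\dd Q/\dd\tilde P$ with respect to $\hat P$. Relative entropy decreases under projection, so by the entropy inequality
\begin{equation*}
H(Q\,|\,P) \leq H(Q\,|\,\tilde P) + \lambda\,\bE_{\hat Q}[N] \leq (1+\eps)H(Q\,|\,\tilde P) + \eps\log\bE_{\hat P}\big[e^{\lambda N/\eps}\big].
\end{equation*}
The last term equals $\eps(e^{\lambda/\eps} - 1)\bE_{\hat P}[N]$.
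\end{proof}

Let $\bar d_n(\alpha,\beta)$ be the smallest expected fraction of sites of $\Lambda_n$ at which two configurations with laws $\alpha$ and $\beta$ differ. By Kantorovich duality, it is the supremum of $\ip{f}{\alpha - \beta}$ over the functions $f$ on $\{0,1\}^{\Lambda_n}$ with $\max_x\vn{\nabla_x f} \leq n^{-d}$. The last two estimates compare this distance with the cost. Put
\begin{equation*}
\omega(\eps) := \eps\,\big(\cmax - \log(\cmin\,\eps)\big), \qquad 0 < \eps \leq 1,
\end{equation*}
and note that $\omega(\eps) \to 0$ as $\eps \downarrow 0$.

\begin{lemma} \label{lemma:steering}
If $\bar d_n(\alpha,\beta) \leq \eps \leq 1$, then $I^n_\eps(\beta\,|\,\alpha) \leq n^d\omega(\eps)$.
\end{lemma}

\begin{proof}
If $\xi$ and $\zeta$ differ at $k$ sites, then $p^n_\eps(\xi,\zeta) \geq e^{-\cmax\eps n^d}(\cmin\,\eps)^k$, as one sees by flipping each of these sites once, in any order, and no other site. Insert a coupling that is optimal for $\bar d_n$ into $H(\pi\,|\,\alpha\otimes p^n_\eps) \leq -\int\log p^n_\eps \, \dd\pi$.
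\end{proof}

\begin{lemma} \label{lemma:transport}
For all $t,\eps > 0$ there are $\delta > 0$ and $n_0$ such that for $n \geq n_0$, all $\alpha \in \cP(\Omega)$ and all laws $\beta$ on $\{0,1\}^{\Lambda_n}$,
\begin{equation*}
I^n_t(\beta\,|\,\alpha) \leq \delta n^d \quad \text{implies} \quad \bar d_n(\beta,\alpha S(t)) \leq \eps.
\end{equation*}
In particular, $\bar d_n(\alpha p^n_t,\alpha S(t)) \leq \eps$ for $n \geq n_0$.
\end{lemma}

\begin{proof}
Marton's inequality \cite{Mar96}, \cite[Theorem 8.2]{BLM13} states that a product measure $\mathbf{P}$ with $N$ factors and any measure $\mathbf{Q}$ can be coupled so that the expected number of differing coordinates is at most $(N H(\mathbf{Q}\,|\,\mathbf{P})/2)^{1/2}$.

Draw the initial configuration from $\alpha$ and apply this to the tilted clocks, with one coordinate for each site of $\Lambda_n$. By \eqref{eqn:tilt} and Jensen's inequality, the tilted and the original clocks differ on average at no more than $n^d\sqrt{\delta/2}$ sites. Run the block chain with the tilted clocks and the infinite system with the original ones. Let $x$ be at distance more than $R$ from the complement of $\Lambda_n$. The two spins at $x$ agree at time $t$ if the original clocks satisfy $\cE_x(R,t)$ and no clock within distance $R$ has been changed. So for integers $R \geq b(t+1)$,
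\begin{equation*}
\bar d_n(\beta,\alpha S(t)) \leq 2dR/n + e^{-R/b} + (2R+1)^d\sqrt{\delta/2}.
\end{equation*}
Choose first $R$, and then $\delta$ and $n_0$.
\end{proof}

\subsection{A lower bound from independent blocks}

For $f \in D$ and large $\ell$, let $f^{(\ell)}$ be the average of those translates $f\circ\tau_x$, $x \in \Lambda_\ell$, that depend only on the spins in $\Lambda_\ell$. Then $f^{(\ell)} = \ip{f}{L_\ell} + O(1/\ell)$ uniformly, and $\ip{f^{(\ell)}}{\nu} = \ip{f}{\nu}$ for $\nu \in \cP_\tau(\Omega)$. In the next proposition and in Section \ref{sect:path}, $n$ may be restricted to any subsequence.

\begin{proposition} \label{prop:patching}
Let $\cF \subseteq D$ be finite and let $T,\eps > 0$. The following holds for all sufficiently large $\ell$. Suppose that $L_n(\sigma^n) \to \rho$. Let $\cT \subseteq [0,T]$ be a finite set containing $0$, and let $P^\ell_\rho$ be the law at the times in $\cT$ of the block chain on $\Lambda_\ell$ started from $\rho$. Let $Q$ be a law on the same space, with time marginals $Q_t$ and $Q_0 = \rho_{\Lambda_\ell}$. Then
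\begin{multline*}
\liminf_{n \to \infty} n^{-d}\log\PR_{\sigma^n}\left[ |\ip{f}{L_n(\sigma_t)} - \ip{f^{(\ell)}}{Q_t}| \leq \eps \text{ for all } f \in \cF,\ t \in \cT \right] \\
\geq -(1+\eps)\,\ell^{-d}H(Q\,|\,P^\ell_\rho) - \eps.
\end{multline*}
\end{proposition}

\begin{proof}
We first choose the blocks. Cut $\Lambda_n$ into cubes of side $\lfloor\sqrt n\rfloor$ and discard the remainder. In each cube choose an independent uniform $z \in \Lambda_\ell$, and keep the blocks $z + \ell y + \Lambda_\ell$, $y \in \bZ^d$, that it contains. The number of blocks on which $\sigma^n$ shows a given pattern $\xi$ has mean $(n/\ell)^d(\rho(\xi) + o(1))$ and variance $O(n^{3d/2})$. By Chebyshev's inequality we can fix the choices so that this number is $(n/\ell)^d(\rho(\xi) + o(1))$ for every $\xi$. The blocks cover all but $o(n^d)$ sites of $\Lambda_n$.

Let $Q^n$ be the law under which the blocks are independent, and a block with initial pattern $\xi$ follows $Q$ conditioned to start in $\xi$. If $\rho(\xi) = 0$, we let it follow the block chain. In the notation of Lemma \ref{lemma:cutting},
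\begin{equation*}
H(Q^n\,|\,\tilde P) = (n/\ell)^d\big(H(Q\,|\,P^\ell_\rho) + o(1)\big).
\end{equation*}
Let $E_n$ be the event that, for all $f \in \cF$ and $t \in \cT$, the average of $f^{(\ell)}$ over the blocks at time $t$ is within $\eps/2$ of $\ip{f^{(\ell)}}{Q_t}$. By the law of large numbers, $Q^n[E_n] \to 1$. This average differs from $\ip{f}{L_n(\sigma_t)}$ by $O(1/\ell) + o(1)$, so for large $\ell$ and $n$ the event $E_n$ implies the event in the statement. Now combine
\begin{equation*}
Q^n[E_n]\log P[E_n] \geq -H(Q^n\,|\,P) - \log 2
\end{equation*}
with Lemma \ref{lemma:cutting}, and take $\ell \geq C_\eps T/\eps$.
\end{proof}

\section{Proof of Theorem \ref{The:path}} \label{sect:path}

Write $\gamma_n(t) = L_n(\sigma_t)$. The rate function is good by Lemma \ref{lemma:action}. It suffices to prove exponential tightness together with local upper and lower bounds \cite[Sections 1.2 and 4.1]{DZ98}. At a continuous path, the Skorokhod topology and the uniform topology have the same neighbourhoods.

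\smallskip

\textit{Step 1. Exponential tightness.} Let $f \in D$. For large $n$, $\ip{f}{L_n}$ depends on at most $2n^d$ spins, and a flip changes it by at most $n^{-d}\tn{f}$. The number of rings at these sites in a time interval of length $2\delta$ is Poisson with mean at most $8\cmax\delta n^d$. By Chernoff's bound, for all $\eps, M > 0$ there is $\delta > 0$ such that for large $n$
\begin{equation} \label{eqn:modulus}
\sup_\sigma \PR_\sigma\Big[ \sup_{|t-s| \leq \delta} |\ip{f}{\gamma_n(t) - \gamma_n(s)}| > \eps \Big] \leq e^{-Mn^d}.
\end{equation}
As $\cP(\Omega)$ is compact, this gives exponential tightness \cite[Chapter 4]{FK06}. It also gives the local upper bound at discontinuous paths.

\smallskip

\textit{Step 2. Upper bound.} Let $\gamma$ be continuous. All limit points of empirical measures are translation invariant, so we may assume that $\gamma$ takes values in $\cP_\tau(\Omega)$. For $f \in D$ and $F = n^d\ip{f}{L_n}$ we have, uniformly,
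\begin{equation*}
e^{-F}Ae^F = \sum_y c_y(e^{\nabla_y F} - 1) = n^d\cH(L_n,f) + O(n^{d-1}),
\end{equation*}
because $\nabla_y F = (\cD f)\circ\tau_y$ for the sites $y \in \Lambda_n$ that are not near the boundary. The process $\exp\{F(\sigma_t) - F(\sigma_0) - \int_0^t e^{-F}Ae^F(\sigma_s)\,\dd s\}$ is a martingale. Applying this on each time interval of $\mathbf{f}$, we get
\begin{equation*}
\sup_\sigma \bE_\sigma\big[\exp\{n^dJ_{\mathbf{f}}(\gamma_n)\}\big] \leq e^{O(n^{d-1})}.
\end{equation*}
We use Chebyshev's inequality given $\sigma_0$, the continuity of $J_{\mathbf{f}}$ at $\gamma$, and the upper bound at time $0$. This yields
\begin{equation*}
\inf_{O \ni \gamma}\limsup_{n \to \infty} n^{-d}\log\PR[\gamma_n \in O] \leq -I_0(\gamma(0)) - J_{\mathbf{f}}(\gamma),
\end{equation*}
where $O$ runs over open sets. Optimise over $\mathbf{f}$ and apply Lemma \ref{lemma:action}.

\smallskip

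\textit{Step 3. Lower bound.} Let $a := \cA_{[0,T]}(\gamma) < \infty$ and let $O$ be a neighbourhood of $\gamma$. There is a finite $\cF \subseteq D$ such that, for all small $\eps$, $O$ contains the paths $\gamma'$ with $\sup_t|\ip{f}{\gamma'(t) - \gamma(t)}| \leq 3\eps$ for all $f \in \cF$. Fix $M > (1+\eps)(a+\eps) + \eps$. Choose a grid $\cT = \{0 = t_0 < \dots < t_k = T\}$ with mesh $\delta$ so small that, for $f \in \cF$, \eqref{eqn:modulus} holds and $\ip{f}{\gamma}$ oscillates by at most $\eps$ between neighbouring grid points.

Let $Q$ be the Markov law obtained by concatenating optimal couplings for the costs $I^\ell_{t_i - t_{i-1}}(\gamma(t_i)\,|\,\gamma(t_{i-1}))$. Its marginals are those of $\gamma$ on $\Lambda_\ell$. By Lemma \ref{lemma:projection}, for large $\ell$,
\begin{equation*}
H(Q\,|\,P^\ell_{\gamma(0)}) = \sum_{i=1}^k I^\ell_{t_i - t_{i-1}}(\gamma(t_i)\,|\,\gamma(t_{i-1})) \leq \ell^d(a + \eps).
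\end{equation*}
We apply Proposition \ref{prop:patching}, discard the event in \eqref{eqn:modulus}, and let $\eps \downarrow 0$. This gives
\begin{equation*}
\liminf_{n \to \infty} n^{-d}\log\PR_{\sigma^n}[\gamma_n \in O] \geq -a \qquad \text{whenever } L_n(\sigma^n) \to \gamma(0).
\end{equation*}
The same holds along subsequences. Hence for each $\eps > 0$ there is a neighbourhood $O_0$ of $\gamma(0)$ such that $\PR_\sigma[\gamma_n \in O] \geq e^{-(a+\eps)n^d}$ for all large $n$ and all $\sigma$ with $L_n(\sigma) \in O_0$. The lower bound at time $0$ for $O_0$ completes the proof. \qed

\section{Proof of Theorems \ref{The:ergodic} and \ref{The:erosion}} \label{sect:stationary}

\subsection{Bounds for arbitrary stationary measures}

The quasi-potential is the cost of producing $\nu$ from the most favourable starting point in the distant past. We compare it with the cost of producing $\nu$ from the least favourable one. For laws $\beta$ on $\{0,1\}^{\Lambda_n}$ and $\nu \in \cP_\tau(\Omega)$, define
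\begin{equation*}
W^n_T(\beta) := \max_\xi H(\beta\,|\,p^n_T(\xi,\cdot)), \qquad V(\nu) := \inf_{T > 0}\limsup_{n \to \infty} n^{-d}W^n_T(\nu).
\end{equation*}
By convexity of relative entropy, $W^n_T(\beta)$ is convex in $\beta$ and non-increasing in $T$. Thus $V$ is convex. From \eqref{eqn:chain} we get
\begin{equation} \label{eqn:Wchain}
W^n_{T+t}(\beta) \leq W^n_T(\alpha) + I^n_t(\beta\,|\,\alpha).
\end{equation}

\begin{proposition} \label{prop:bounds}
Let $\mu$ be any stationary measure and let $\nu \in \cP_\tau(\Omega)$.
\begin{enumerate}[(a)]
\item For closed $F \subseteq \cP(\Omega)$, $\limsup_n n^{-d}\log\mu[L_n \in F] \leq -\inf_F U$.
\item For every neighbourhood $O$ of $\nu$, $\liminf_n n^{-d}\log\mu[L_n \in O] \geq -V(\nu)$.
\item $U(\nu) \leq \underline h(\nu\,|\,\mu) \leq \overline h(\nu\,|\,\mu) \leq V(\nu) \leq \omega(1)$.
\item If $U(\nu) = 0$, then for every $t > 0$ there is $\rho \in \cP_\tau(\Omega)$ with $\nu = \rho S(t)$.
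\end{enumerate}
\end{proposition}

\begin{proof}
By stationarity, $\mu[E]$ lies between the infimum and the supremum over $\sigma$ of $\PR_\sigma[\sigma_T \in E]$. Every sequence of configurations $\sigma^n$ has a subsequence along which $L_n(\sigma^n)$ converges. It therefore suffices, in (a) and (b), to bound probabilities at time $T$ along such subsequences.

For (a), Theorem \ref{The:path} gives the upper bound $-\inf_F U_T$. Since $F$ is compact, $\inf_F U_T \uparrow \inf_F U$ by Lemma \ref{lemma:U}.

For (b), we apply Proposition \ref{prop:patching} with $\cT = \{0,T\}$ and with $Q$ the product of $\rho_{\Lambda_\ell}$ and an arbitrary law $\beta$. Given $\cF$, $T$ and $\eps$, we find for all large $\ell$ and all $\beta$ that
\begin{multline} \label{eqn:stationary_lower}
\liminf_{n \to \infty} n^{-d}\log\mu\left[ |\ip{f}{L_n} - \ip{f^{(\ell)}}{\beta}| \leq \eps \text{ for all } f \in \cF \right] \\
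\geq -(1+\eps)\,\ell^{-d}W^\ell_T(\beta) - \eps.
\end{multline}
The choice $\beta = \nu_{\Lambda_\ell}$ gives (b).

For (c), let $f \in D$. The entropy inequality gives
\begin{equation*}
n^{-d}H(\nu_{\Lambda_n}\,|\,\mu_{\Lambda_n}) \geq \ip{f}{\nu} - n^{-d}\log\ip{\exp\{n^df^{(n)}\}}{\mu}.
\end{equation*}
By (a) and the upper bound in Varadhan's lemma,
\begin{equation*}
\underline h(\nu\,|\,\mu) \geq \ip{f}{\nu} - \sup_\rho\{\ip{f}{\rho} - U(\rho)\}.
\end{equation*}
The supremum of the right-hand side over $f$ is $U(\nu)$, because $U$ is convex and lower semi-continuous and $D$ is dense in $C(\Omega)$. Next, $\mu$ is a mixture of the measures $\delta_\sigma S(T)$. Convexity and Lemma \ref{lemma:cutting} for the single block $\Lambda_n$ give
\begin{equation*}
H(\nu_{\Lambda_n}\,|\,\mu_{\Lambda_n}) \leq (1+\eps)W^n_T(\nu) + C_\eps Tn^{d-1},
\end{equation*}
so $\overline h(\nu\,|\,\mu) \leq V(\nu)$. Finally, $W^n_1(\nu) \leq n^d\omega(1)$ by Lemma \ref{lemma:steering}.

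For (d), let $\gamma$ be a path of zero action ending in $\nu$ and put $\rho = \gamma(-t)$. Lemmas \ref{lemma:projection} and \ref{lemma:transport} give $\bar d_n(\nu,\rho S(t)) \to 0$. Both measures are translation invariant, so testing against the functions $f^{(n)}$ shows that they are equal.
\end{proof}

\subsection{Proof of Theorem \ref{The:ergodic}}

By Proposition \ref{prop:bounds}, parts (a) and (b) follow once we show that $V \leq U$ on $\cP_\tau(\Omega)$.

Let $\gamma$ be optimal for $U(\nu)$ and let $0 < \eps \leq 1/3$. Choose $t$ with $\phi(t) \leq \eps$. By Condition \ref{cond:ergodic} and the dual formula for $\bar d_n$,
\begin{equation} \label{eqn:forget}
\bar d_n(\alpha S(t),\alpha'S(t)) \leq \eps \qquad \text{for all } n \text{ and all } \alpha,\alpha' \in \cP(\Omega).
\end{equation}
Take $\delta$ from Lemma \ref{lemma:transport}. The total action of $\gamma$ is finite, so there is $s > 0$ with $\cA_{[-s-t,-s]}(\gamma) < \delta$. By Lemmas \ref{lemma:projection} and \ref{lemma:transport}, for large $n$,
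\begin{equation} \label{eqn:quiet}
\bar d_n\big(\gamma(-s),\gamma(-s-t)S(t)\big) \leq \eps.
\end{equation}
Together with \eqref{eqn:forget} and the last statement of Lemma \ref{lemma:transport}, this gives $\bar d_n(\gamma(-s),p^n_t(\xi,\cdot)) \leq 3\eps$ for all $\xi$. Lemma \ref{lemma:steering} and \eqref{eqn:chain} then yield $W^n_{t+3\eps}(\gamma(-s)) \leq n^d\omega(3\eps)$. From time $-s$ onward we follow $\gamma$. By \eqref{eqn:Wchain} and Lemma \ref{lemma:projection},
\begin{equation*}
W^n_{t+3\eps+s}(\nu) \leq n^d\big(\omega(3\eps) + U(\nu)\big) + O(n^{d-1}).
\end{equation*}
Hence $V(\nu) \leq U(\nu) + \omega(3\eps)$, and we let $\eps \downarrow 0$.

For (c), $h(\mu\,|\,\mu) = 0$ is trivial. If $U(\nu) = 0$, then Proposition \ref{prop:bounds} (d) gives $|\ip{f}{\nu - \mu}| \leq \phi(t)\tn{f}$ for all $t$ and all $f \in D$. So $\nu = \mu$. \qed

\subsection{Proof of Theorem \ref{The:erosion} (a)} \label{sect:holes}

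By Proposition \ref{prop:bounds}, $v := V(\nu)$ is finite, and it suffices to prove that $v = 0$. Let $K$ be as in Definition \ref{def:erosion} and fix an integer $M > 2b(K+1) + 1$. We will show that
\begin{equation} \label{eqn:self_improving}
v \leq (1 - M^{-d})\,v.
\end{equation}

Write $\Ent$ for Shannon entropy and $s(\nu) = \lim_\ell \ell^{-d}\Ent(\nu_{\Lambda_\ell})$. This limit is the conditional entropy of one spin given its lexicographic past \cite[Section 15.2]{Ge11}. The chain rule therefore gives $\Ent(\nu_G) \geq |G|s(\nu)$ for every finite set $G$.

Let $0 < \eps \leq 1$ and choose $T$ with $\limsup_\ell \ell^{-d}W^\ell_T(\nu) < v + \eps$. Then fix $\ell$, and put $R = b(K+1)\ell$, such that
\begin{gather*}
W^\ell_T(\nu) \leq \ell^d(v+\eps), \qquad \Ent(\nu_{\Lambda_\ell}) \leq \ell^d(s(\nu) + \eps), \\
C_\eps T/\ell \leq \eps, \qquad e^{-R/b} \leq \eps/3,
\end{gather*}
and such that the event in Definition \ref{def:erosion} has probability at least $1 - \eps/3$. Consider the blocks $B_z = \ell z + \Lambda_\ell$ that are contained in $\Lambda_n$. Those with $z \in M\bZ^d$ are called \emph{holes}. Let $G$ be the union of the other blocks, so that $n^{-d}|G| \to 1 - M^{-d}$. Fix $\xi \in \{0,1\}^{\Lambda_n}$.

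\smallskip

\textit{Step 1. Creating $\nu$ outside the holes.} Let $\tilde P$ be the product of the laws $p_T^{B_z}(\xi,\cdot)$ over $B_z \subseteq G$. Then
\begin{equation*}
H(\nu_G\,|\,\tilde P) = \sum_{B_z \subseteq G}\Big( H\big(\nu_{B_z}\,|\,p^{B_z}_T(\xi,\cdot)\big) + \Ent(\nu_{B_z}) \Big) - \Ent(\nu_G) \leq |G|(v + 2\eps).
\end{equation*}
Let $\alpha$ be the law on $\{0,1\}^{\Lambda_n}$ that has marginal $\nu_G$ on $G$ and, given the spins in $G$, the same conditional law as $p^n_T(\xi,\cdot)$. By the chain rule and Lemma \ref{lemma:cutting},
\begin{equation} \label{eqn:perforated}
H(\alpha\,|\,p^n_T(\xi,\cdot)) \leq |G|\big((1+\eps)(v+2\eps) + \eps\big).
\end{equation}

\textit{Step 2. The dynamics fills the holes.} Take $\sigma_0$ with law $\nu$ and $\eta_0$ with law $\alpha$, equal on $G$ and independent of the clocks. Run the infinite system from $\sigma_0$ and the block chain on $\Lambda_n$ from $\eta_0$.

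Let $x$ be at distance more than $R + \ell$ from the complement of $\Lambda_n$. By the choice of $M$, the sites within distance $R$ of $x$ meet at most one hole, and outside this hole they belong to $G$. On $\cE_x(R,K\ell)$, the spin $\eta_{K\ell}(x)$ is thus the spin of the infinite system started from $\sigma_0$ with at most one hole overwritten by $\eta_0$. On the event of Definition \ref{def:erosion}, translated to that hole, this spin equals $\sigma_{K\ell}(x)$. So $\eta_{K\ell}(x) \neq \sigma_{K\ell}(x)$ with probability at most $2\eps/3$. Since $\nu$ is stationary, we obtain for large $n$, uniformly in $\xi$,
\begin{equation*}
\bar d_n(\alpha p^n_{K\ell},\nu) \leq \eps.
\end{equation*}

\textit{Step 3. Correcting the remaining errors.} Relative entropy does not increase under the kernel $p^n_{K\ell}$. By \eqref{eqn:chain} and Lemma \ref{lemma:steering},
\begin{equation*}
H\big(\nu_{\Lambda_n}\,|\,p^n_{T+K\ell+\eps}(\xi,\cdot)\big) \leq H(\alpha\,|\,p^n_T(\xi,\cdot)) + n^d\omega(\eps).
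\end{equation*}
Insert \eqref{eqn:perforated}, take the maximum over $\xi$ and let $n \to \infty$. The result is
\begin{equation*}
v \leq (1 - M^{-d})\big((1+\eps)(v+2\eps) + \eps\big) + \omega(\eps).
\end{equation*}
As $M$ does not depend on $\eps$, \eqref{eqn:self_improving} follows. \qed

\subsection{Proof of Theorem \ref{The:erosion} (b)}

Put $y_i = \ip{f}{\mu^i}$. The function $u_f$ is convex and lower semi-continuous, and its infimum is attained when finite. The upper bound follows from Proposition \ref{prop:bounds} (a).

We have just proved that $V(\mu^0) = V(\mu^1) = 0$. By convexity, $V$ and $U$ vanish on all mixtures of these measures. So for $y \in [y_0,y_1]$ we have $u_f(y) = 0$, and Proposition \ref{prop:bounds} (b) gives the lower bound at $y$. Conversely, if $U(\nu) = 0$, then $\nu$ lies between $\delta_{\mathbf{0}}S(t)$ and $\delta_{\one}S(t)$ for all $t$ by Proposition \ref{prop:bounds} (d). Hence $\ip{f}{\nu} \in [y_0,y_1]$.

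By symmetry, it remains to prove the lower bound at a point $y > y_1$ with $u_f(y) < \infty$. Let $\nu$ attain $u_f(y)$, let $\gamma$ be optimal for $U(\nu)$, and let $0 < \eps \leq 1/2$. Choose $t$ such that the densities of ones under $\delta_{\one}S(t)$ and $\mu^1$ differ by at most $\eps$. Choose $s$ such that \eqref{eqn:quiet} holds for large $n$, which did not require Condition \ref{cond:ergodic}. Choose $T$ such that $W^\ell_T(\mu^1) \leq \eps\ell^d$ for large $\ell$.

Both $\gamma(-s-t)S(t)$ and $\mu^1$ are dominated by $\delta_{\one}S(t)$. For large $\ell$ we can therefore couple configurations $X$ and $Y$ on $\Lambda_\ell$, with laws $\gamma(-s)$ and $\mu^1$, such that the expected number of sites with $X(x) > Y(x)$ is at most $2\eps\ell^d$. The law $\alpha$ of $X \vee Y$ satisfies $\bar d_\ell(\mu^1,\alpha) \leq 2\eps$.

Given $(X,Y)$, run the block chain from $X \vee Y$ with the tilted clocks $\mathbf{Q}_X$ that belong to $I^\ell_s(\nu\,|\,\gamma(-s))$. Let $\beta$ be its law at time $s$. By attractiveness $\beta$ dominates $\nu_{\Lambda_\ell}$, so $\ip{f^{(\ell)}}{\beta} \geq y$. Relative entropy decreases under measurable maps, so \eqref{eqn:tilt} gives $I^\ell_s(\beta\,|\,\alpha) \leq I^\ell_s(\nu\,|\,\gamma(-s))$. By \eqref{eqn:Wchain} and Lemmas \ref{lemma:steering} and \ref{lemma:projection}, for large $\ell$,
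\begin{equation*}
W^\ell_{T+2\eps+s}(\beta) \leq \ell^d\big(2\eps + \omega(2\eps) + u_f(y)\big).
\end{equation*}
The same bound holds for $\mu^1_{\Lambda_\ell}$, and hence for the convex combination $\beta'$ of $\beta$ and $\mu^1_{\Lambda_\ell}$ that satisfies $\ip{f^{(\ell)}}{\beta'} = y$. Apply \eqref{eqn:stationary_lower} to $\beta'$ and let $\eps \downarrow 0$. \qed

\section{Examples} \label{sect:examples}

We first verify Condition \ref{cond:ergodic} for two classes of systems. We then establish linear erosion for Toom's model and related systems, and finish with discrete time.

\subsection{Attractive systems and weak interactions}

\begin{proposition} \label{prop:attractive}
Condition \ref{cond:ergodic}, and hence Theorem \ref{The:ergodic}, holds for every attractive system with a unique stationary measure. It also holds under the condition $M < \epsilon$ of \cite[Theorem I.4.1]{Li85}.
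\end{proposition}

\begin{proof}
In the attractive case, let $\phi(t)$ be the difference between the densities of ones under $\delta_{\one}S(t)$ and $\delta_{\mathbf{0}}S(t)$. It tends to $0$ because $\mu^0 = \mu^1$. Any two processes built from the same clocks lie between those started from $\mathbf{0}$ and $\one$. They thus differ at a given site at time $t$ with probability at most $\phi(t)$, which gives the condition. In the second case, the cited theorem gives the condition with an exponentially decaying $\phi$.
\end{proof}

Examples are the noisy voter model and, wherever they are ergodic, the majority vote model and Toom's model \eqref{eqn:Toom}. A critical point at which the stationary measure is unique is included.

\subsection{Toom's model and other eroders}

Fix $d$, $r$ and $\cmax$. Fix also sets $N_1,\dots,N_m$ of sites within distance $r$ of the origin, and linear forms $\lambda_1,\dots,\lambda_m$ on $\bR^d$ such that
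\begin{equation*}
\sum_i \lambda_i = 0, \qquad \lambda_i \geq 0 \text{ on } N_i \text{ for all } i, \qquad \lambda_m \geq 1 \text{ on } N_m.
\end{equation*}
The next condition is a continuous time form of Toom's eroder criterion.

\begin{condition} \label{cond:eroder}
\begin{enumerate}[(a)]
\item If $\sigma = 1$ on $\{0\} \cup N_i$ for some $i$, then $c(\sigma) \leq \theta$.
\item If $\sigma(0) = 0$ and $\sigma = 1$ on $N_m$, then $c(\sigma) \geq 1$.
\end{enumerate}
\end{condition}

\begin{proposition} \label{prop:eroder}
There is $\theta^* > 0$ with the following property. If Condition \ref{cond:eroder} holds with $\theta \leq \theta^*$, then $\delta_{\one}S(t)$ converges to a stationary measure $\mu^1$ that erodes linearly and satisfies $\mu^1[\sigma(0) = 0] \leq 1/4$.
\end{proposition}

\begin{proof}
We use Lemma \ref{lemma:renormalisation}, and the terminology introduced before it, with the forms
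\begin{equation*}
\varphi_i(x,j) = m\lambda_i(x) - j \quad (i < m), \qquad \varphi_m(x,j) = m\lambda_m(x) + (m-1)j.
\end{equation*}
Let the clocks run for all real times. Take $t_0 > 0$ and $R = \lceil b(t_0+1) \rceil$. The point $(x,j) \in \bZ^{d+1}$ stands for the site $x$ at time $jt_0$. It is called a \emph{fault} if one of the following happens during $((j-1)t_0,jt_0]$:
\begin{enumerate}[(i)]
\item a clock $(y,0)$ with $|y - x| \leq R$ rings with a mark at most $\theta$;
\item the clock $(x,1)$ has no ring with a mark at most $1$;
\item an influence path that ends at $x$ does not stay within distance $R - 2r$ of $x$.
\end{enumerate}
This has probability at most $(2R+1)^dt_0\theta + 2e^{-t_0}$. Choosing first $t_0$ large and then $\theta^*$ small, we make Lemma \ref{lemma:renormalisation} applicable to the set $F$ of faults.

\smallskip

\textit{Step 1. A zero that is not a fault has, for each $i$, an $i$-parent that is a zero.} Let $(x,j) \notin F$ carry a zero, and trace this zero back in time. If it was created during the interval, the mark exceeded $\theta$. By Condition \ref{cond:eroder} (a), some site of $x + N_i$ carried a zero just before. We continue from that zero. The rings we meet form an influence path, so by (iii) and (i) the argument can be repeated until we reach time $(j-1)t_0$. We arrive at a zero at a site $y$ with $|y - x| \leq R$ and $\lambda_i(y - x) \geq 0$. For $i < m$, $(y,j-1)$ is an $i$-parent.

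For $i = m$ we need $\lambda_m(y-x) \geq 1$, which holds if we move at least once. If the spin at $x$ is $0$ throughout the interval, consider a ring of $(x,1)$ with a mark at most $1$. By Condition \ref{cond:eroder} (b), some site of $x + N_m$ carries a zero at that moment, and we move there.

\smallskip

\textit{Step 2. Discrepancies are connected to the past.} Consider two processes built from the same clocks during $((j-1)t_0,jt_0]$, and suppose that they differ at $(x,j)$. A discrepancy can only be created at a ring within distance $r$ of an existing one. So either they differ at $(x,j-1)$, or there is an influence path with sites $y_1,\dots,y_k = x$ and a discrepancy at some $(y_0,j-1)$ with $|y_0 - y_1| \leq r$.

In the second case, let $q$ be the last index with $|y_q - y_1| \leq R - 2r$. If $q = k$, then $|x - y_0| \leq R$. Otherwise $|y_{q+1} - y_0| \leq R$, and the points $(y_{q+1},j),\dots,(y_k,j)$ are faults by (iii). In all cases, $(x,j)$ is $R$-connected through faults to a discrepancy at level $j-1$.

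\smallskip

\textit{Step 3. Convergence.} Start $\sigma$ and $\eta$ from $\one$ at times $-T'$ and $-T$, where $T' > T > 0$, and set them equal to $\one$ at earlier times. Let $Z$ be the set of points $(x,j)$ with $jt_0 \geq -T'$ that are faults or at which one of the processes has a zero. By Step 1, every point of an $R$-connected component of $Z$ is a fault or is explained in that component.

If $\sigma_0(0) \neq \eta_0(0)$, Step 2 shows that the component of the origin reaches a level $j$ with $jt_0 < -T + t_0$. On $E_k$ this is impossible when $T > (K_0R_k + 1)t_0$. By translation invariance, $\delta_{\one}S(t)$ therefore converges to some $\mu^1 \in \cP_\tau(\Omega)$, which is stationary by the Feller property.

On $E_0$ the origin does not belong to $Z$. Otherwise its component would be finite and free of faults, and an earliest point of it could not be explained. Hence $\mu^1[\sigma(0) = 0] \leq 1/4$.

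\smallskip

\textit{Step 4. Erosion.} Let $\ell = R_k$. Start $\sigma$ from $\one$ at time $-T'$. Let $\eta$ agree with $\sigma$ at negative times, and overwrite it in any way on $\Lambda_\ell$ at time $0$. Define $Z$ as before and add the set $\Lambda_\ell\times\{0\}$, whose points have norm less than $R_k$. By Step 2, all discrepancies lie in the component of the origin. On $E_k$ there is thus none at level $\lfloor K_0\ell \rfloor + 1$, and the processes agree from then on.

So with $K = (K_0+1)t_0$, the event in Definition \ref{def:erosion} has probability at least $\PR[E_k]$ when $\sigma_0$ has law $\delta_{\one}S(T')$. By Lemma \ref{lemma:speed} and the Borel--Cantelli lemma, for almost all realisations of the clocks this event depends on finitely many initial spins. Its probability is therefore a continuous function of $\sigma_0$, and the bound passes to the limit $\mu^1$. Finally, $\PR[E_k] \to 1$.
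\end{proof}

\begin{proof}[Proof of Theorem \ref{The:Toom}]
Take $r = 1$, $\cmax = 2$ and
\begin{gather*}
N_1 = \{e_2\}, \qquad N_2 = \{e_1\}, \qquad N_3 = \{e_1,e_2\}, \\
\lambda_1(x) = -x_1, \qquad \lambda_2(x) = -x_2, \qquad \lambda_3(x) = x_1 + x_2.
\end{gather*}
The rates \eqref{eqn:Toom} satisfy Condition \ref{cond:eroder} with $\theta = \theta_0$. After exchanging $0$ and $1$ they satisfy it with $\theta = \theta_1$. Apply Proposition \ref{prop:eroder} in both cases.
\end{proof}

\subsection{Toom's automaton in discrete time}

In the original model, all sites of $\bZ^2$ simultaneously adopt the majority of the spins at $x$, $x+e_1$ and $x+e_2$. Independently at each site, an outcome $0$ is then changed to $1$ with probability $\theta_1$, and an outcome $1$ to $0$ with probability $\theta_0$.

\begin{proposition} \label{prop:PCA}
For all sufficiently small $\theta_0,\theta_1 > 0$, the extremal phases of this automaton satisfy $h(\mu^0\,|\,\mu) = h(\mu^1\,|\,\mu) = 0$ for every stationary measure $\mu$.
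\end{proposition}

\begin{proof}
Drive the automaton by independent uniform variables, where an outcome is changed if the variable is at most the relevant $\theta_i$. Call $(x,j)$ a fault if its variable is at most $\theta_0 \vee \theta_1$. A zero that is not a fault is preceded by a zero in each of the sets $x + \{0,e_2\}$, $x + \{0,e_1\}$ and $x + \{e_1,e_2\}$. A discrepancy is preceded by a discrepancy within distance $1$. These facts replace Steps 1 and 2 in the proof of Proposition \ref{prop:eroder}. Steps 3 and 4, with $t_0 = 1$ and $R = R^*$, show that $\mu^1$ erodes linearly. By symmetry, so does $\mu^0$.

Define block chains by resampling the spins in $\partial B$ uniformly at each step, and define $I$, $W$ and $V$ with integer times. Put $\lambda = -\log(\theta_0 \wedge \theta_1)$. The proofs of $\overline h \leq V$ in Proposition \ref{prop:bounds} and of $V(\nu) = 0$ in Section \ref{sect:holes} use four properties of the dynamics, which we now check.

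First, influence travels at speed at most $1$. Second, Lemma \ref{lemma:cutting} holds, since each boundary site contributes at most a factor $e^\lambda$ per step to the density. Third, $V \leq \lambda$, since $p^n_1(\xi,\zeta) \geq e^{-\lambda n^2}$. Fourth, for stationary $\nu$, Lemma \ref{lemma:steering} is replaced by
\begin{equation*}
I^n_1(\nu\,|\,\alpha) \leq \lambda\big(3n^2\,\bar d_n(\alpha,\nu) + |\partial\Lambda_n|\big).
\end{equation*}
To prove this, couple $X$ with law $\alpha$ and $Y$ with law $\nu$ optimally, and let $Y'$ arise from $Y$ by one step of the automaton. Then $X$ and the restriction of $Y'$ to $\Lambda_n$ form a coupling of $\alpha$ and $\nu_{\Lambda_n}$. Given $(X,Y)$, the law of this restriction and $p^n_1(X,\cdot)$ are product measures. They differ only at sites in $\partial\Lambda_n$ and at sites whose neighbourhood contains a disagreement between $X$ and $Y$. Each such site contributes at most $\lambda$ to the relative entropy, and convexity gives the bound. With these four properties, both proofs apply as written.
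\end{proof}

\section{Appendix: A renormalisation lemma} \label{sect:appendix}

The lemma below combines Toom's linear forms \cite{To80} with a multi-scale argument of the kind used by G\'acs and Reif \cite{GR88} and by Bramson and Gray \cite{BG91}. We give a full proof, because we need a version that allows an arbitrary island around the origin.

Write points of $\bZ^{d+1}$ as $u = (x,j)$, call $j$ the time, and put $\varphi_0(x,j) = -j$. Let $\varphi_1,\dots,\varphi_m$ be linear forms on $\bR^{d+1}$ whose sum is zero. Given an integer $R$, a set $\cC$ is \emph{$R$-connected} if any two of its points are joined within $\cC$ by steps of length at most $R$. We call $u'$ an \emph{$i$-parent} of $u$ if
\begin{equation*}
|u' - u| \leq R, \qquad \varphi_0(u' - u) \geq 1, \qquad \varphi_i(u' - u) \geq 1.
\end{equation*}
A point is \emph{explained} in $\cC$ if it has an $i$-parent in $\cC$ for each $i \in \{1,\dots,m\}$.

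\begin{lemma} \label{lemma:renormalisation}
There are integers $R^*$ and $C$, depending only on $d$ and the forms, such that the following holds for $R \geq R^*$. Take independent random variables indexed by $\bZ^{d+1}$. Let $F$ be a random set such that each event $\{u \in F\}$ has probability at most $R^{-C}$ and is determined by the variables within distance $R$ of $u$. Then there are $K_0 < \infty$, integers $R_k \uparrow \infty$, and events $E_k$ with $\PR[E_0] \geq 3/4$ and $\PR[E_k] \to 1$, with the following properties.
\begin{enumerate}[(a)]
\item Let $\cC$ be an $R$-connected set that contains the origin and is bounded below in time, and in which every $u \in \cC \setminus F$ with $|u| \geq R_k$ is explained. On $E_k$, all $u \in \cC$ satisfy $|u| \leq K_0R_k$.
\item On $E_0$ there is no $u \in F$ with $|u| \leq K_0R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a \geq 1$ with $|\varphi_i(u)| \leq a|u|$ for all $i$ and $u$. Put
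\begin{equation*}
\kappa = \frac{1}{2R}, \qquad M = 1 + \frac{a}{\kappa}, \qquad K_0 = 3M, \qquad R_0 = R, \qquad R_{k+1} = 2^kR^4R_k.
\end{equation*}
For $\kappa' > 0$, the cones $\Gamma_i(\kappa') = \{v \mid \varphi_0(v) \wedge \varphi_i(v) \geq \kappa'|v|\}$ are closed under addition. For every $w$ there is an index $i \geq 1$ such that
\begin{equation} \label{eqn:avoid}
|w + v| \geq |w|/M \qquad \text{for all } v \in \Gamma_i(\kappa).
\end{equation}
Indeed, the forms sum to zero, so $\varphi_i(w) \geq 0$ for some $i$. For this $i$ we have $a|w+v| \geq \varphi_i(w+v) \geq \kappa|v| \geq \kappa(|w| - |w+v|)$.

\smallskip

\textit{Step 1. Bad points.} The points of $F$ are called $0$-bad. A point $u$ is $(k+1)$-bad if within distance $R_{k+1}$ of $u$ there are two $k$-bad points that are more than $4R_k$ apart. Whether $u$ is $k$-bad depends on the variables within distance $R_0 + \dots + R_k \leq 2R_k$. The supremum $q_k$ over $u$ of the probability of this event therefore satisfies
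\begin{equation*}
q_{k+1} \leq (3R_{k+1})^{2(d+1)}q_k^2.
\end{equation*}
For $R \geq 3$ we have $\log(3R_{k+1}) \leq (k+3)^2\log R$. Summing the resulting bounds on $2^{-k-1}\log q_{k+1} - 2^{-k}\log q_k$ gives $q_k \leq (R^{C'}q_0)^{2^k}$, with $C'$ depending only on $d$.

Let $E_k$ be the event that for every $k' \geq k$ there is no $k'$-bad point within distance $3R_{k'+1}$ of the origin. Then
\begin{equation*}
\PR[E_k^c] \leq \sum_{k' \geq k}(7R_{k'+1})^{d+1}R^{(C'-C)2^{k'}}.
\end{equation*}
For large $C$ this is at most $1/4$ and tends to $0$ as $k \to \infty$. Property (b) holds because $K_0R_0 \leq 3R_1$ for large $R$.

\smallskip

\textit{Step 2. Steps on scale $k$.} We show that there are constants $\kappa_k \in [\kappa,1]$ with the following property. Let $\cC$ be $R$-connected with diameter at least $R_k$. Let $u \in \cC$ not be $k$-bad, and let all points of $\cC\setminus F$ within distance $2R_k$ of $u$ be explained. Then for each $i$ there is $u' \in \cC$ with
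\begin{equation*}
0 < |u' - u| \leq R_k, \qquad u' - u \in \Gamma_i(\kappa_k).
\end{equation*}
We call the move from $u$ to $u'$ a $(k,i)$-step. It lowers the time by at least $1$.

For $k = 0$, take an $i$-parent and $\kappa_0 = 1/R$. Assume the claim for $k$, and let $u$ satisfy its hypotheses for $k+1$. Put $\delta_k = 18MR_k/\kappa$. Then $\delta_k/R_{k+1} \leq 108a\,2^{-k}R^{-2}$, which is at most $1/2$ for large $R$. Start at $u$. As long as the current point is at distance less than $R_{k+1}/2$ from $u$, proceed as follows. If it is not $k$-bad, make a $(k,i)$-step. If it is a $k$-bad point $z$, make the detour described next.

All $k$-bad points within distance $R_{k+1}$ of $u$ are within distance $4R_k$ of $z$. Since $\cC$ is $R$-connected and has diameter at least $R_{k+1}$, it contains a point $w$ with $5MR_k \leq |w - z| \leq 6MR_k$. By \eqref{eqn:avoid} there is $i'$ such that all points of $w + \Gamma_{i'}(\kappa)$ are at distance at least $5R_k$ from $z$. Jump to $w$, and make $(k,i')$-steps until the displacement $v$ from $w$ first satisfies $|v| \geq 11MR_k/\kappa$. These steps are available. The points visited are within distance $\delta_k$ of $z$, hence within distance $R_{k+1}$ of $u$, and they are too far from $z$ to be $k$-bad. At the end of the detour,
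\begin{equation*}
\varphi_0(w + v - z) \geq 11MR_k - 6MR_k > 4R_k.
\end{equation*}
We are now earlier in time than all $k$-bad points within distance $R_{k+1}$ of $u$, so no second detour occurs.

The procedure stops at a point $u' \in \cC$ with $R_{k+1}/2 \leq |u' - u| \leq R_{k+1}$. We can write $u' - u = v' + e$ with $v' \in \Gamma_i(\kappa_k)$ and $|e| \leq \delta_k$. For $\varphi \in \{\varphi_0,\varphi_i\}$ this gives
\begin{equation*}
\varphi(u' - u) \geq \kappa_k|u' - u| - (a+1)\delta_k \geq \kappa_{k+1}|u' - u|,
\end{equation*}
where $\kappa_{k+1} := \kappa_k - 2(a+1)\delta_k/R_{k+1}$. The sum of all decrements is at most $432a(a+1)R^{-2}$, which is less than $1/(2R)$ for large $R$. Hence $\kappa_{k+1} \geq \kappa$.

\smallskip

\textit{Step 3. Proof of (a).} Suppose that $E_k$ holds and that $w \in \cC$ satisfies $|w| > K_0R_k$. Choose $i$ as in \eqref{eqn:avoid}, and let $u \in \cC \cap (w + \Gamma_i(\kappa))$. Then $|u| \geq 3R_k$, so $3R_{k'} \leq |u| < 3R_{k'+1}$ for some $k' \geq k$. The point $u$ is not $k'$-bad, all points within distance $2R_{k'}$ of $u$ have norm at least $R_k$, and $\cC$ has diameter at least $|u|$. By Step 2 there is a $(k',i)$-step from $u$, and it leads to an earlier point of $\cC \cap (w + \Gamma_i(\kappa))$. Starting from $w$, we can repeat this forever. This contradicts the assumption that $\cC$ is bounded below in time.
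\end{proof}

\end{document}
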